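\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hh}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\Hil}{\mathscr H}
\newcommand{\Sv}{\mathscr S}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title[The spectrum of a stratum]{The spectrum of a stratum above $1/4$ is absolutely continuous}
\author{Claude}
\date{Autonomous unpublished manuscript}

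\begin{abstract}
Let $\hh$ be a connected component of a stratum of translation surfaces of genus at least two. We prove that above $1/4$ the foliated Laplacian of $\hh$ has Lebesgue spectrum of infinite multiplicity, with no eigenvalues and no singular continuous part. As a consequence, the even functions in $L^2(\hh)$ form the direct sum of the regular representation of $PSL(2,\R)$ and countably many irreducible representations of eigenvalue at most $1/4$. We also locate the closure of the Siegel-Veech transforms in this decomposition.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

On the space of flat tori, the square-integrable functions split into two parts. Siegel transforms span the constants and the continuous spectrum. Their orthogonal complement consists of cusp forms and has discrete spectrum, with infinitely many eigenvalues above $1/4$. Athreya, Cheung and Masur~\cite{ACM} proved that Siegel-Veech transforms on any stratum are square-integrable, and asked what they span. Behind this question lies the problem of finding the spectral decomposition of a stratum.

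Our main result, Theorem~\ref{theorem:main}, is that in genus at least two the spectrum above $1/4$ is purely absolutely continuous. In particular, the Maass forms of the modular surface have no analogue on any stratum of higher genus.

\subsection{Strata}\label{sec:strata}
A translation surface is a compact Riemann surface $X$ with a nonzero holomorphic $1$-form $\om=dx+i\,dy$. We write $\Sigma$ for its set of zeros and $\La_\om\subset\R^2$ for the set of holonomy vectors of its oriented saddle connections. Throughout, $\hh$ is the area one locus in a connected component of a stratum of genus $g\ge2$, and $\mu$ is its Masur-Veech probability measure. The group $G=SL(2,\R)$ acts ergodically on $(\hh,\mu)$, and hence unitarily on $L^2(\hh)$ by $(gf)(\om)=f(g^{-1}\om)$. Put $K=SO(2)$. A function is \emph{even} if $f(-\om)=f(\om)$.

\subsection{The foliated Laplacian}\label{sec:laplacian}
The $G$-orbits foliate $K\backslash\hh$ by hyperbolic surfaces. Their Laplacians define a self-adjoint operator $\Delta\ge0$ on the $K$-invariant functions. It is the restriction of $(1-\Omega)/4$, where $\Omega$ is the Casimir operator, normalized as in \S\ref{sec:notation}. Avila, Gou\"ezel and Yoccoz~\cite{AGY} showed that $\Delta$ has a spectral gap, and the spectrum below $1/4$ is governed by the following result.

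\begin{theorem*}\cite{AG}
For every $\epsilon>0$, the spectrum of $\Delta$ in $[0,1/4-\epsilon]$ consists of finitely many eigenvalues of finite multiplicity.
\end{theorem*}

Above $1/4$, Athreya, Lagac\'e, M\"oller and Raum~\cite{ALMR} decomposed the stratum of tori with two marked points, which is a homogeneous space. To our knowledge, the spectral type has not been determined for any stratum of higher genus. Our main result is:

\begin{Theorem}\label{theorem:main}
The spectrum of $(1-\Omega)/4$ on $L^2(\hh)$ is purely absolutely continuous in $(1/4,\infty)$. On $K$-invariant functions it is Lebesgue spectrum of infinite multiplicity on this half-line. In particular, $\Delta$ has no square-integrable eigenfunction with eigenvalue greater than $1/4$.
\end{Theorem}

Phillips and Sarnak~\cite{PS} showed how cusp forms can dissolve into the continuous spectrum when a hyperbolic surface is deformed. For strata, they are all absent.

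\subsubsection{The decomposition}
For $\lambda\ge0$, let $\pi_\lambda$ be the irreducible unitary representation of $G$ with a $K$-invariant vector of eigenvalue $\lambda$. It is trivial for $\lambda=0$, in the complementary series for $0<\lambda<1/4$, and in the principal series for $\lambda\ge1/4$.

\begin{Theorem}\label{theorem:plancherel}
As a representation of $G$,
$$L^2(\hh)_{\rm even}\;\cong\;L^2(PSL(2,\R))\;\oplus\;\bigoplus_j\pi_{\lambda_j},$$
where $(\lambda_j)$ is the countable family of eigenvalues of $\Delta$, with multiplicity. All $\lambda_j$ lie in $[0,1/4]$, and only finitely many lie below any given number less than $1/4$.
\end{Theorem}

Thus the small eigenvalues are the only feature of this representation that can depend on the stratum.

\subsection{Siegel-Veech transforms}\label{sec:SV}
For a bounded, compactly supported Borel function $f$ on $\R^2$, Veech~\cite{Veech} defined $\widehat f(\om)=\sum_{v\in\La_\om}f(v)$.

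\begin{theorem*}\cite{ACM}
Every such transform $\widehat f$ belongs to $L^2(\hh)$.
\end{theorem*}

Let $\Sv$ be the closure in $L^2(\hh)$ of the space of these transforms. The next theorem addresses the question of~\cite{ACM}.

\begin{Theorem}\label{theorem:closure}
There are a set $\mathcal E\subset[0,1/4)$ of eigenvalues of $\Delta$, containing $0$, and a measurable function $m:(1/4,\infty)\to\{1,2\}$ such that
$$\Sv\;\cong\;\bigoplus_{\lambda\in\mathcal E}\pi_\lambda\;\oplus\;\int^\oplus_{(1/4,\infty)}m(\lambda)\,\pi_\lambda\,d\lambda .$$
The orthogonal complement of $\Sv$ in $L^2(\hh)_{\rm even}$ is the sum of $L^2(PSL(2,\R))$ and of representations $\pi_\lambda$ with $0<\lambda\le1/4$.
\end{Theorem}

So the complement of the transforms, which is discrete in genus one, contains the whole regular representation of $PSL(2,\R)$ in higher genus.

\subsection{Other invariant measures}\label{sec:other}
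By Eskin and Mirzakhani~\cite{EM}, every ergodic $G$-invariant probability measure on a stratum is the affine measure of an affine invariant submanifold $\M$. The \emph{rel leaves} of $\M$ are the leaves along which absolute periods are constant. We say that $\M$ has \emph{no rel} if these leaves are points. The \emph{singular subspace} of a unitary representation of $G$ is the part on which $(1-\Omega)/4$ has point or singular continuous spectrum in $(1/4,\infty)$.

\begin{Theorem}\label{theorem:affine}
Let $\M$ be an affine invariant submanifold.
\begin{enumerate}
\item Every function in the singular subspace of $L^2(\M)$ is almost everywhere constant along rel leaves.
\item If $\M$ has no rel and is not a closed orbit, the singular subspace of $L^2(\M)$ is zero.
\end{enumerate}
\end{Theorem}

\subsection{Method}\label{sec:method}
Matrix coefficients of the Teichm\"uller flow in a principal series have the form
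$$e^{-t}(\ell_+e^{i\tau t}+\ell_-e^{-i\tau t})+O(e^{-2t}).$$
Differentiating a test function along a contracted rel direction gains a factor $e^{-t}$. By the theorem of F. and M. Riesz, this forces both leading terms to vanish on the singular spectrum, and the two conditions together force the whole singular part of the derivative to vanish. A deformation of the absolute periods gives no such gain, because of the Kontsevich-Zorich cocycle. However, writing cohomology classes as $1$-forms turns the resulting correlation into a matrix coefficient on the space of surfaces with a marked point. Moving the marked point is a rel direction, so the first argument applies there. No analysis of the cusps is needed for absolute continuity.

Several ingredients have a history. The differential equation for matrix coefficients is used as in Ratner~\cite{Ratner}, and the functionals $\ell_\pm$ are the horocycle-invariant distributions of Flaminio and Forni~\cite{FF}. The gain from a contracted vector field is familiar from representations of $SL(2,\R)\ltimes\R^2$~\cite{HT}, and from the band structure of Ruelle resonances~\cite{DFG,FGL}. The last of these papers also brings in cohomology through closed forms. Our treatment of Siegel-Veech transforms adapts the wave equation method of Lax and Phillips~\cite{LP}; for second moments on closed orbits see~\cite{BF}. We do not use the ergodicity of rel foliations, for which see~\cite{CW,Winsor}.

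\subsubsection{What is not proved}
We do not decide whether $1/4$ is an eigenvalue, which small eigenvalues occur, or where $m(\lambda)$ equals $2$. For odd functions we prove absolute continuity but do not compute multiplicities. For affine invariant submanifolds with rel other than strata, we obtain only part (1) of Theorem~\ref{theorem:affine}.

\subsection{Organization of the paper}
In \S\ref{sec:criterion} we give a criterion for a vector to be orthogonal to the singular subspace. We apply it to rel and marked points in \S\ref{sec:rel}, and to absolute periods in \S\ref{sec:absolute}. This proves Theorem~\ref{theorem:affine} and the absolute continuity in Theorem~\ref{theorem:main}. In \S\ref{sec:transforms} we use Siegel-Veech transforms to compute the multiplicity. In \S\ref{sec:decomposition} we prove Theorems~\ref{theorem:plancherel} and~\ref{theorem:closure}.

\section{Matrix coefficients and singular spectrum}\label{sec:criterion}

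\subsection{Notation}\label{sec:notation}
We use the standard representation theory of $G$; see~\cite{HT,Knapp}. Put
$$H=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad U=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad V=\begin{pmatrix}0&0\\1&0\end{pmatrix},$$
and $a_t=\exp(tH)$. The element $\Theta=U-V$ generates $K$, and a vector has \emph{weight} $m$ if $\Theta f=imf$. The operator $R=H+i(U+V)$ raises weights by $2$. The Casimir element is
\begin{equation}\label{eq:casimir}
\Omega=(H+1)^2+4VU=H^2+(U+V)^2-\Theta^2+1 .
\end{equation}

The irreducible unitary representations with $\Omega<0$ are the principal series with $\Omega=-\tau^2$, $\tau>0$. In such a representation the weights are all the even or all the odd integers, each with multiplicity one. The operator $R$ is injective on each weight space, and no nonzero matrix coefficient is square-integrable.

Let $\Hil$ be a unitary representation on a separable Hilbert space. Write it as a direct integral $\int^\oplus\Hil_\zeta\,d\zeta$ of irreducibles, with Casimir values $\Omega(\zeta)$. Where $\Omega(\zeta)<0$, put $\tau(\zeta)=\sqrt{-\Omega(\zeta)}$. The singular subspace $\Hil_s$ is the closed span of the vectors supported on sets $\{\zeta:\tau(\zeta)\in S\}$, where $S\subset(0,\infty)$ is Lebesgue null. It is $G$-invariant. An equivariant isometry maps singular subspaces into singular subspaces.

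\subsection{Laplace transforms}
For smooth vectors $f,h$ and $\re z>1$, set
$$L_{f,h}(z)=\int_0^\infty e^{(1-z)t}\ip{a_tf}{h}\,dt .$$

\begin{lemma}\label{lemma:laplace}
The function $L_{f,h}$ extends holomorphically to $\{\re z>0,\ \im z\ne0\}$. There is a complex measure $\beta_{f,h}$ on $\R\setminus\{0\}$, finite on compact sets, such that for every compact interval $J\subset\R\setminus\{0\}$ the difference
$$L_{f,h}(z)-\int_J\frac{d\beta_{f,h}(\sigma)}{z-i\sigma}$$
extends holomorphically across the interior of $iJ$. If $f\perp\Hil_s$, then $\beta_{f,h}$ is absolutely continuous.
\end{lemma}

\begin{proof}
Suppose first that $\Hil$ is irreducible, so that $\Omega$ is a real scalar. Let $u(t)=e^t\ip{a_tf}{h}$. Since $a_tV=e^{-2t}Va_t$, equation \eqref{eq:casimir} gives
\begin{equation}\label{eq:ode}
u''(t)-\Omega u(t)=4e^{-t}\ip{a_tUf}{Vh}.
\end{equation}
Taking Laplace transforms, $(z^2-\Omega)L_{f,h}(z)=B_z(f,h)$, where
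$$B_z(f,h)=\ip{(z+1+H)f}{h}+4\int_0^\infty e^{-(z+1)t}\ip{a_tUf}{Vh}\,dt .$$
This is holomorphic for $\re z>-1$. On compact subsets of that half-plane,
\begin{equation}\label{eq:Bbound}
|B_z(f,h)|\le C(\|f\|+\|Hf\|+\|Uf\|)(\|h\|+\|Vh\|),
\end{equation}
with $C$ independent of the representation.

In general we integrate over $\zeta$ and obtain
\begin{equation}\label{eq:integral}
L_{f,h}(z)=\int\frac{B_z(f_\zeta,h_\zeta)}{z^2-\Omega(\zeta)}\,d\zeta .
\end{equation}
The bound \eqref{eq:Bbound} is integrable in $\zeta$ by the Cauchy-Schwarz inequality, and $|z^2-\Omega(\zeta)|\ge|\im z^2|$. This gives the holomorphic extension.

For a relatively compact Borel set $S\subset(0,\infty)$, define
\begin{equation}\label{eq:beta}
\beta_{f,h}(\pm S)=\int_{\tau(\zeta)\in S}\frac{B_{\pm i\tau(\zeta)}(f_\zeta,h_\zeta)}{\pm2i\tau(\zeta)}\,d\zeta .
\end{equation}
Suppose that $J\subset(0,\infty)$; the other case is the same. In \eqref{eq:integral}, the $\zeta$ with $\Omega(\zeta)\notin\{-\sigma^2:\sigma\in J\}$ contribute a function holomorphic near the interior of $iJ$. For the remaining $\zeta$, the integrand is $k_\zeta(z)/(z-i\tau)$, where $k_\zeta(z)=B_z(f_\zeta,h_\zeta)/(z+i\tau)$ and $\tau=\tau(\zeta)$. The quotient $(k_\zeta(z)-k_\zeta(i\tau))/(z-i\tau)$ is holomorphic near $iJ$. By \eqref{eq:Bbound} and Cauchy's estimate, it has a bound integrable in $\zeta$. This proves the second assertion, and the last follows from \eqref{eq:beta}.
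\end{proof}

We will need a local form of the theorem of F. and M. Riesz. That theorem says that a finite measure on $\R$ whose Fourier transform vanishes on a half-line is absolutely continuous.

\begin{lemma}\label{lemma:riesz}
Let $\beta$ be a finite complex measure on $\R$ and $J$ an open interval. Suppose that $C_\beta(z)=\int(z-i\sigma)^{-1}d\beta(\sigma)$, defined for $\re z>0$, extends holomorphically across $iJ$. Then $\beta$ is absolutely continuous on $J$.
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(J)$. For $z=\epsilon+iy$ with $0<\epsilon\le1$,
$$C_{\chi\beta}(z)=\chi(y)C_\beta(z)+\int\frac{\chi(\sigma)-\chi(y)}{z-i\sigma}\,d\beta(\sigma).$$
Both terms on the right are uniformly bounded, and the left side is $O(1/|y|)$ for large $|y|$. So the $L^2(dy)$ norms of $C_{\chi\beta}(\epsilon+iy)$ are bounded as $\epsilon\to0$. Since $C_{\chi\beta}$ is the Laplace transform of $b(t)=\int e^{it\sigma}\chi\,d\beta$, Plancherel's theorem gives $b\in L^2(0,\infty)$.

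Choose $k\in L^2(\R)$ whose Fourier transform equals $b$ on $(0,\infty)$. The measure $(1-i\sigma)^{-1}(\chi\beta-k\,d\sigma)$ is finite. Its Fourier transform vanishes on $(0,\infty)$, because $(1-i\sigma)^{-1}=\int_0^\infty e^{-s}e^{is\sigma}ds$. It is therefore absolutely continuous, and so is $\chi\beta$.
\end{proof}

\subsection{The two leading coefficients}

\begin{lemma}\label{lemma:two}
In a principal series with $\Omega=-\tau^2<0$, let $e\ne0$ have weight $m$, and let $f$ be a sum of vectors of weights $m$ and $m+2$. If $B_{i\tau}(f,e)=B_{-i\tau}(f,e)=0$, then $f=0$.
\end{lemma}

\begin{proof}
For any smooth vector $\varphi$, solving \eqref{eq:ode} gives
\begin{equation}\label{eq:asymptotic}
e^t\ip{a_t\varphi}{e}=\ell_+(\varphi)e^{i\tau t}+\ell_-(\varphi)e^{-i\tau t}+O(e^{-t}),
\end{equation}
and this expansion may be differentiated once. Comparing residues of Laplace transforms, $\ell_\pm(\varphi)=B_{\pm i\tau}(\varphi,e)/(\pm2i\tau)$.

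Differentiation gives $\ell_\pm(H\varphi)=(\pm i\tau-1)\ell_\pm(\varphi)$. The relation $a_tV=e^{-2t}Va_t$ gives $\ell_\pm(V\varphi)=0$. As $R=H+i\Theta+2iV$, we find
$$\ell_\pm(Re)=(\pm i\tau-1-m)\,\ell_\pm(e).$$

Next, $\ell_\pm(e)\ne0$. Indeed, $a_t$ is conjugate to $a_{-t}$ by an element of $K$, so $\ip{a_te}{e}$ is real and $\ell_-(e)=\overline{\ell_+(e)}$. If both numbers vanished, then $\ip{a_te}{e}$ would be $O(e^{-2t})$. The radial density of Haar measure is $\sinh 2t$, so this matrix coefficient would be square-integrable, which is impossible.

Now write $f=ce+c'Re$. The hypothesis says that $c+c'(\pm i\tau-1-m)=0$ for both signs. Since $\tau\ne0$, we get $c=c'=0$.
\end{proof}

\begin{Prop}\label{prop:criterion}
Let $f\in\Hil$ be a sum of smooth vectors of weights $m$ and $m+2$. Let $\mathscr D$ be a set of smooth vectors dense in the weight $m$ subspace. Suppose that for each $h\in\mathscr D$ there are smooth vectors $f',h'$ in some unitary representation $\Hil'$ such that
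\begin{enumerate}
\item $f'\perp\Hil'_s$, where $f'=0$ is allowed;
\item $L_{f,h}-L_{f',h'}$ extends holomorphically across $i\R\setminus\{0\}$.
\end{enumerate}
Then $f\perp\Hil_s$.
\end{Prop}

\begin{proof}
By Lemmas~\ref{lemma:laplace} and~\ref{lemma:riesz}, both $\beta_{f',h'}$ and $\beta_{f,h}-\beta_{f',h'}$ are absolutely continuous. Hence so is $\beta_{f,h}$, for every $h\in\mathscr D$.

Fix a relatively compact null set $S\subset(0,\infty)$. Then $\beta_{f,h}(\pm S)=0$ for all $h\in\mathscr D$. By \eqref{eq:casimir}, a vector $h_\zeta$ of weight $m$ in a principal series satisfies
$$\|Hh_\zeta\|^2+\|(U+V)h_\zeta\|^2=(1+m^2+\tau(\zeta)^2)\|h_\zeta\|^2 .$$
So $\|Vh_\zeta\|\le C\|h_\zeta\|$ whenever $\tau(\zeta)\in S$. By \eqref{eq:Bbound}, the right side of \eqref{eq:beta} is then a continuous functional of $h$ on the whole weight $m$ subspace, and it vanishes on $\mathscr D$. It follows that $B_{\pm i\tau(\zeta)}(f_\zeta,\cdot)$ vanishes on the weight $m$ subspace of $\Hil_\zeta$ for almost every $\zeta$ with $\tau(\zeta)\in S$.

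For these $\zeta$, Lemma~\ref{lemma:two} gives $f_\zeta=0$. (If the weight $m$ does not occur in $\Hil_\zeta$, then $f_\zeta=0$ by parity.) As $S$ was arbitrary, $f\perp\Hil_s$.
\end{proof}

\section{Rel and marked points}\label{sec:rel}

\subsection{Equivariant vector fields}
Let $e_1,e_2$ be the standard basis of $\R^2$, so that $a_te_2=e^{-t}e_2$.

\begin{Prop}\label{prop:fields}
Let $G$ act smoothly on a manifold $Z$, preserving a smooth positive measure. Let $D_v$ be divergence-free smooth vector fields on $Z$, depending linearly on $v\in\R^2$, with $g_*D_v=D_{gv}$. Then every $\Psi$ in the singular subspace of $L^2(Z)$ satisfies $D_v\Psi=0$ in the sense of distributions.
\end{Prop}

\begin{proof}
Let $\varphi\in C_c^\infty(Z)$ have weight $k$, and put $f=D_{e_2}\varphi$. The vector $e_2$ is a sum of vectors of weights $\pm1$ in $\C^2$, so $f$ has weights $k\pm1$. For $h\in C_c^\infty(Z)$,
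$$\ip{a_tf}{h}=e^{-t}\ip{D_{e_2}a_t\varphi}{h}=-e^{-t}\ip{a_t\varphi}{D_{e_2}h}.$$
Thus $L_{f,h}(z)=-L_{\varphi,D_{e_2}h}(z+1)$. By Lemma~\ref{lemma:laplace}, the right side is holomorphic for $\re z>-1$, $\im z\ne0$. Proposition~\ref{prop:criterion}, with $f'=0$, shows that $\ip{D_{e_2}\varphi}{\Psi}=0$.

The expansion of a test function into weight vectors converges in $C_c^\infty(Z)$, so this holds for every test function $\varphi$. By equivariance it holds for every $v$ in place of $e_2$.
\end{proof}

\subsection{Rel}\label{sec:relsetup}
Let $\M$ be an affine invariant submanifold. Passing to a finite cover only enlarges the singular subspace. After normalizing, adding a level structure and labelling the zeros, we may therefore assume that $\M$ is a manifold carrying a universal family of surfaces.

In period coordinates, $\M$ is the set of pairs $(x,y)\in T\times T=\R^2\otimes T$ of area one, where $T\subset H^1(X,\Sigma;\R)$ is a flat subbundle. The group $G$ acts on the factor $\R^2$, and the affine measure is induced by Lebesgue measure.

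The kernel of the map $T\to H^1(X;\R)$ is a trivial flat bundle, since the zeros are labelled. For a flat section $r$ of this kernel, the fields $D_v=v\otimes r$ are constant in period coordinates and preserve area. They satisfy the hypotheses of Proposition~\ref{prop:fields}, and as $r$ varies they span the tangent spaces of the rel leaves. This proves Theorem~\ref{theorem:affine}(1).

\subsection{Marked points}
Let $\M^\sharp$ be the space of surfaces in $\M$ with a marked point in $X\setminus\Sigma$. Its measure is the affine measure on the base times area on the fibers. The group $G$ acts on it through the affine maps $X\to gX$.

\begin{Cor}\label{cor:marked}
If $f\in L^2(\M^\sharp)$ has integral zero on almost every fiber, then $f$ is orthogonal to the singular subspace of $L^2(\M^\sharp)$.
\end{Cor}

\begin{proof}
Apply Proposition~\ref{prop:fields} to the fields that move the marked point with velocity $v$. The fibers $X\setminus\Sigma$ are connected, so every function in the singular subspace is constant on almost every fiber.
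\end{proof}

\section{Absolute periods}\label{sec:absolute}

\subsection{Transverse derivatives}
Suppose now that $\M$ has no rel and is not a closed orbit. We identify $T$ with its image in $H^1(X;\R)$, and write $b\cdot b'=\int_Xb\wedge b'$. The intersection form is nondegenerate on $T$. This is clear for the minimal stratum $\hh(2g-2)$, and it is proved in general in~\cite{AEM}. Hence
$$T^\perp=\{b\in T:\ b\cdot x=b\cdot y=0\}$$
is a nonzero symplectic bundle. It is $G$-invariant under parallel transport, and the tangent bundle of $\M$ is the sum of the $G$-directions and $\R^2\otimes T^\perp$.

For a smooth compactly supported section $\varphi$ of $T^\perp\otimes\C$, define
$$\delta_v\varphi=\dv(v\otimes\varphi)\in C_c^\infty(\M).$$
The group $G$ acts on sections by parallel transport, and $g_*(v\otimes\varphi)=gv\otimes g\varphi$. Therefore $g\,\delta_v\varphi=\delta_{gv}(g\varphi)$.

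\begin{Prop}\label{prop:absolute}
Every function $\delta_v\varphi$ is orthogonal to the singular subspace of $L^2(\M)$.
\end{Prop}

\begin{proof}
As in Proposition~\ref{prop:fields}, we may assume that $v=e_2$ and that $\varphi$ has a single weight $k$. Then $f=\delta_{e_2}\varphi$ has weights $k\pm1$. Let $h\in C_c^\infty(\M)$. Integration by parts gives
\begin{equation}\label{eq:parts}
\ip{a_tf}{h}=-e^{-t}\int_\M d\bar h\,(e_2\otimes a_t\varphi).
\end{equation}
Choose a smooth compactly supported section $\psi$ of $T^\perp\otimes\C$ such that $dh(e_2\otimes b)=b\cdot\psi$ for all $b\in T^\perp$.

We now represent $\varphi$ and $\psi$ by closed forms. Near any point of $\M$, the bundle $H^1(X;\R)$ has a flat basis dual to closed curves avoiding $\Sigma$. These classes are represented by smooth families of closed $1$-forms supported near those curves. Using a partition of unity on $\M$, we obtain fiberwise closed forms
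$$\alpha=f_1\,dx+f_2\,dy,\qquad \eta=h_1\,dx+h_2\,dy,$$
with $f_i,h_i\in C_c^\infty(\M^\sharp)$, whose classes are $\varphi$ and $\psi$.

The section $a_t\varphi$ is represented by the push-forward of $\alpha$ under the affine maps, which is
$$e^{-t}(a_tf_1)\,dx+e^t(a_tf_2)\,dy .$$
Taking the wedge product with $\bar\eta$ and integrating, we turn \eqref{eq:parts} into
\begin{equation}\label{eq:key}
\ip{a_tf}{h}_{L^2(\M)}=\ip{a_tf_2}{h_1}_{L^2(\M^\sharp)}-e^{-2t}\ip{a_tf_1}{h_2}_{L^2(\M^\sharp)} .
\end{equation}
The last term is $O(e^{-2t})$, so $L_{f,h}-L_{f_2,h_1}$ extends holomorphically to $\re z>-1$. Moreover, on each fiber,
$$\int_Xf_2\,dx\wedge dy=\int_Xdx\wedge\alpha=x\cdot\varphi=0 .$$
By Corollary~\ref{cor:marked}, $f_2$ is orthogonal to the singular subspace of $L^2(\M^\sharp)$. Proposition~\ref{prop:criterion} now applies with $(f',h')=(f_2,h_1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:affine}(2)}
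Let $\Psi$ lie in the singular subspace. By Proposition~\ref{prop:absolute}, the distribution $\Psi$ is annihilated by all smooth vector fields in $\R^2\otimes T^\perp$, and hence by their brackets.

Fix a point $(x,y)$, where $x\cdot y=1$, and choose $b,b'\in T^\perp$ at this point with $b\cdot b'=1$. Extend $b$ to the local section
$$\varphi_b=b-(b\cdot y)x+(b\cdot x)y$$
of $T^\perp$, and extend $b'$ in the same way. Put $P_b=(\varphi_b,0)$ and $Q_b=(0,\varphi_b)$. At the chosen point, differentiation gives
$$[P_b,P_{b'}]=(-2y,0),\qquad [Q_b,Q_{b'}]=(0,2x),\qquad [P_b,Q_{b'}]=(x,-y).$$
These three vectors span the $G$-directions. So the fields annihilating $\Psi$ span the tangent space at every point, and $\Psi$ is locally constant. Then $\Omega\Psi=\Psi$. Since $\Psi$ lies in the spectral subspace where $\Omega<0$, we conclude that $\Psi=0$.\qed

\subsection{Merging the zeros}
Theorem~\ref{theorem:affine}(2) applies to the components of $\hh(2g-2)$. To pass to the other strata, we use two results of Kontsevich and Zorich~\cite{KZ}.

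First, the closure of any component $\hh$ contains a component $\hh'$ of $\hh(2g-2)$. Second, near a point of $\hh(2g-2)$, the space of all genus $g$ differentials (of any area) has a holomorphic orbifold chart $\mathcal U\times\mathcal P$. The first coordinate is the absolute period. The second is a polynomial
$$p(z)=z^{2g-2}+c_2z^{2g-4}+\dots+c_{2g-2}$$
with small coefficients, and the differential is $p(z)\,dz$ near its zeros.

\begin{lemma}\label{lemma:merge}
The space of functions in $L^2(\hh)$ that are constant along rel leaves admits a $G$-equivariant isometric embedding into $L^2(\hh')$.
\end{lemma}

\begin{proof}
Extend functions to all areas by scale invariance. In the chart above, the stratum containing $\hh$ is $\mathcal U\times\mathcal P_\kappa$, where $\mathcal P_\kappa$ consists of the polynomials with the prescribed root multiplicities. We may choose $\mathcal P$ so that $\mathcal P_\kappa$ is connected, since it is then the image of a complex ball with finitely many hyperplanes removed. In particular, at every point of $\hh'$ the set $\mathcal U\times\mathcal P_\kappa$ lies in the component $\hh$.

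The sets $\{u\}\times\mathcal P_\kappa$ lie in rel leaves. A function $f$ constant along rel leaves therefore agrees almost everywhere in the chart with a function $f'(u)$. These local functions agree on overlaps and define a function $f'$ on $\hh'$. The action of $G$ is continuous on the space of all differentials and linear on absolute periods, so $(gf)'=gf'$.

Let $\mu'$ be the Masur-Veech probability measure on $\hh'$. Applying the construction to indicator functions, $A\mapsto\mu'(A')$ defines a $G$-invariant probability measure on the $\sigma$-algebra of rel-invariant sets. It is absolutely continuous with respect to $\mu$. Its density is $G$-invariant, so it equals $1$ by ergodicity. Hence $f$ and $f'$ have the same distribution.
\end{proof}

By Theorem~\ref{theorem:affine}(1) and Lemma~\ref{lemma:merge}, the singular subspace of $L^2(\hh)$ embeds in that of $L^2(\hh')$. The latter is zero by Theorem~\ref{theorem:affine}(2). This proves the first assertion of Theorem~\ref{theorem:main}, and hence also the absence of eigenvalues.

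\begin{remark}
Let $f,h\in L^2(\hh)$ be smooth vectors, and suppose that the spectral support of $f$ is a compact subset of $(1/4,\infty)$. Solving \eqref{eq:ode} in each component and integrating gives
$$e^t\ip{a_tf}{h}=\int e^{it\sigma}\,d\beta_{f,h}(\sigma)+O(e^{-t}).$$
By the Riemann-Lebesgue lemma, $\ip{a_tf}{h}=o(e^{-t})$. This fails in genus one, where Maass forms contribute oscillating terms of exact order $e^{-t}$.
\end{remark}

\section{Siegel-Veech transforms and multiplicity}\label{sec:transforms}

\subsection{Weighted transforms}
A \emph{coefficient} is a bounded Borel function $W(\om,v)$ of $\om\in\hh$ and $v\in\La_\om$ which is $G$-invariant and even in $v$. Put
$$\widehat f^{\,W}(\om)=\sum_{v\in\La_\om}W(\om,v)f(v).$$
By~\cite{ACM}, this function is in $L^2(\hh)$. It is even, and it depends equivariantly on $f$.

Every $G$-invariant Radon measure on $\R^2\setminus\{0\}$ is a multiple of Lebesgue measure. So, as in~\cite{Veech}, there is a nonnegative Hermitian form $(W_1,W_2)$ on coefficients such that
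\begin{equation}\label{eq:sv}
\int_\hh\sum_{v\in\La_\om}(W_1\overline{W_2})(\om,v)f(v)\,d\mu=(W_1,W_2)\int_{\R^2}f .
\end{equation}

For almost every $\om$, parallel vectors in $\La_\om$ are equal up to sign. Indeed, saddle connections that are parallel on a set of positive measure have proportional classes in $H_1(X,\Sigma;\Z)$, and these classes are primitive.

\begin{lemma}\label{lemma:weights}
There are infinitely many pairwise orthogonal coefficients of positive norm.
\end{lemma}

\begin{proof}
Let $a(\om,v)$ be the largest area of a cylinder parallel to $v$, or $0$ if there is none. For a Borel set $I\subset(0,1]$, let $W_I$ be the indicator function of $\{a\in I\}$. Disjoint sets give orthogonal coefficients. The finite measure $I\mapsto(W_I,W_I)$ is nonzero because cylinders exist. It suffices to show that it has no atoms.

The area of a given cylinder is a real-analytic function on the open subset of $\hh$ where that cylinder persists. Stretching the cylinder and rescaling changes this area unless the cylinder fills the surface. A surface filled by one cylinder has at least three parallel saddle connections with independent classes, so such surfaces form a null set. Thus the area is not locally constant, and its level sets are null.
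\end{proof}

\begin{lemma}\label{lemma:pairs}
The expected number of pairs of nonparallel vectors in $\La_\om\cap B(0,\epsilon)$ is $o(\epsilon^2)$ as $\epsilon\to0$.
\end{lemma}

\begin{proof}
Let $\rho$ be the measure on $\R^2\times\R^2$ giving the expected number of nonparallel pairs. It is $G$-invariant, and by~\cite{ACM} it is finite on $B(0,1)^2$. By rotation invariance, a quarter of the mass of $B(0,\epsilon)^2$ lies in the subset $A$ where the first vector satisfies $|\arg v|\le\pi/4$.

Take $e^t=1/\epsilon$. Then $a_tA$ lies in $B(0,1)^2$, and its pairs satisfy $|\det(v,w)|\le\epsilon^2$ and $|\arg v|\le\epsilon^2$. It has at least $\epsilon^{-2}$ disjoint rotated copies when $\epsilon$ is small. Hence
$$\epsilon^{-2}\rho(A)\le\rho\{(v,w)\in B(0,1)^2:\ 0<|\det(v,w)|\le\epsilon^2\},$$
and the right side tends to zero.
\end{proof}

\subsection{The wave equation}
Let $W$ be a coefficient and $F\in C_c^\infty(\R)$. Put
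$$u(t)=\widehat{f_t}^{\,W},\qquad\text{where}\quad f_t(v)=|v|^{-1}F(\log|v|-t).$$
On functions on $\R^2$, the Casimir element acts as $(r\partial_r+1)^2$. So $u$ is a smooth curve of smooth $K$-invariant vectors, and $u''=\Omega u$. Write $\widetilde F(\sigma)=\int F(s)e^{i\sigma s}\,ds$, and let $\tau$ denote the operator $\sqrt{-\Omega}$ on the spectral subspace $\Omega<0$.

\begin{Prop}\label{prop:wave}
The norm of $u(t)$ is bounded for $t\le0$, and
$$u(t)=e^{t\sqrt\Omega}u^0+e^{it\tau}u^++e^{-it\tau}u^-,$$
where $u^0$ lies in the subspace $\Omega>0$ and $u^\pm$ lie in the subspace $\Omega<0$. For two pairs $(W_1,F_1)$ and $(W_2,F_2)$, and for either choice of sign, the joint spectral measure of $u_1^\pm$ and $u_2^\pm$ in the variable $\tau$ is
\begin{equation}\label{eq:gram}
2\,(W_1,W_2)\,\widetilde F_1(\pm\tau)\,\overline{\widetilde F_2(\pm\tau)}\,d\tau .
\end{equation}
\end{Prop}

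\begin{proof}
Expand $\ip{u_1(t+s)}{u_2(t)}$ as a sum over pairs of vectors. For fixed $s$, the nonparallel pairs contribute $o(1)$ as $t\to-\infty$, by Lemma~\ref{lemma:pairs}. The parallel pairs are $(v,\pm v)$, and their contribution is computed by \eqref{eq:sv}. Thus
\begin{equation}\label{eq:limit}
\lim_{t\to-\infty}\ip{u_1(t+s)}{u_2(t)}=2\,(W_1,W_2)\int_\R e^{is\sigma}\widetilde F_1(\sigma)\overline{\widetilde F_2(\sigma)}\,d\sigma .
\end{equation}
In particular $u(t)$ is bounded for $t\le0$.

By the spectral theorem, we may regard $\Omega$ as a multiplication operator on an $L^2$ space and solve $u''=\Omega u$ pointwise. Boundedness and Fatou's lemma exclude the solution $e^{-t\sqrt\Omega}$ where $\Omega>0$, and the linear solution where $\Omega=0$. Where $\Omega<0$, the solution is $e^{it\tau}u^++e^{-it\tau}u^-$. Fatou's lemma, applied to time averages of its squared modulus, shows that $u^\pm\in L^2$. Let $c$ denote the constant component in the kernel of $\Omega$.

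By dominated convergence, the average of $\ip{u_1(t+s)}{u_2(t)}$ over $t\in[-M,0]$ converges, as $M\to\infty$, to
$$\ip{c_1}{c_2}+\ip{e^{is\tau}u_1^+}{u_2^+}+\ip{e^{-is\tau}u_1^-}{u_2^-}.$$
This is the Fourier transform of a measure on $\R$, whose three terms are carried by $\{0\}$, $(0,\infty)$ and $(-\infty,0)$. Comparing with \eqref{eq:limit} gives $c=0$ and \eqref{eq:gram}.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:main}}
Only the multiplicity remains. Fix $F\ne0$. The entire function $\widetilde F$ is nonzero almost everywhere on $\R$. Take the coefficients $W_1,W_2,\dots$ of Lemma~\ref{lemma:weights}. By \eqref{eq:gram}, the $K$-invariant vectors $u_1^+,u_2^+,\dots$ generate pairwise orthogonal cyclic subspaces for $\Delta$. On each of them the spectral measure is equivalent to Lebesgue measure on $(1/4,\infty)$.\qed

\section{The decomposition}\label{sec:decomposition}

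The irreducible unitary representations of $PSL(2,\R)$ are the $\pi_\lambda$ and the discrete series $D_k^\pm$ for even $k\ge2$. The representation $D_k^\pm$ has extreme weight $\pm k$ and Casimir value $(k-1)^2$. The regular representation consists of the principal series, with Lebesgue spectral type, and of all the discrete series. All its multiplicities are infinite.

\subsection{Discrete series}

\begin{lemma}\label{lemma:discrete}
For every even $k\ge2$, both $D_k^+$ and $D_k^-$ occur in $L^2(\hh)$ with infinite multiplicity.
\end{lemma}

\begin{proof}
Write $\bar G=PSL(2,\R)$, and fix $\epsilon>0$. Since $D_k^\pm$ occurs in $L^2(\bar G)$, there is a nonzero $h\in C_c^\infty(\bar G)$ of weight $\pm k$ with
\begin{equation}\label{eq:weyl}
\|(\Omega-(k-1)^2)h\|\le\epsilon\|h\|.
\end{equation}

Almost every surface in $\hh$ has Veech group contained in $\{\pm I\}$~\cite{Moller}. Choose such a surface in the manifold locus of $\hh/\{\pm I\}$, and a disc $D$ through it transverse to the orbits. If $D$ is small enough, the action map is injective on the product of $D$ with a neighborhood of the support of $h$. In these coordinates $\mu$ is the product of Haar measure and a smooth measure on $D$.

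As $g\ge2$, the disc $D$ has positive dimension. So the functions $h\otimes\chi$ with $\chi\in C_c^\infty(D)$ form an infinite-dimensional space of vectors of weight $\pm k$ satisfying \eqref{eq:weyl}. Hence $(k-1)^2$ is in the essential spectrum of $\Omega$ on this weight space.

It is also an isolated point of that spectrum. The other discrete series give only finitely many values, and the values coming from the $\pi_\lambda$ with $\lambda>0$ stay a definite distance below $1$, by the spectral gap. It is therefore an eigenvalue of infinite multiplicity. The only irreducible unitary representation with this Casimir value and a vector of weight $\pm k$ is $D_k^\pm$.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:plancherel}}
The part of $L^2(\hh)_{\rm even}$ made of the $\pi_\lambda$ is determined by the spectral type and multiplicity of $\Delta$. By Theorem~\ref{theorem:main}, the spectrum above $1/4$ is Lebesgue of infinite multiplicity. By~\cite{AG}, the spectrum in $[0,1/4]$ is pure point and can accumulate only at $1/4$. Lemma~\ref{lemma:discrete} accounts for the discrete series.\qed

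\subsection{Proof of Theorem~\ref{theorem:closure}}
The space $\Sv$ is $G$-invariant and consists of even functions. It contains the constants, since the transform of a disc has nonzero mean. By \eqref{eq:sv} and dominated convergence, $\Sv$ is the closure of the transforms of functions in $C_c^\infty(\R^2\setminus\{0\})$. Its $K$-invariant part is therefore the closed span of the vectors $u(0)$ of Proposition~\ref{prop:wave}, with $W=1$ and $F$ arbitrary.

\subsubsection{The continuous part}
The vectors $u^\pm$ belong to $\Sv$, because they are limits of functions of $\Omega$ applied to $u(0)$ and $u'(0)$. By \eqref{eq:gram},
$$\widetilde F_2(\pm\tau)\,u_1^\pm=\widetilde F_1(\pm\tau)\,u_2^\pm .$$
So the two vectors $u^+$ and $u^-$ attached to a single $F\ne0$ generate, under $\Delta$, the whole $K$-invariant part of $\Sv$ above $1/4$. Each has spectral measure equivalent to Lebesgue measure. The multiplicity is thus $1$ or $2$ almost everywhere.

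\subsubsection{Small eigenvalues}
By Proposition~\ref{prop:wave}, the value $1/4$ is not an eigenvalue on $\Sv$. Let $P$ be the projection onto an eigenspace $\Omega=\nu^2$ with $\nu>0$. Then $Pu(t)=e^{t\nu}Pu(0)$. The vector-valued distribution $F\mapsto Pu(0)$ is therefore $e^{\nu s}\,ds$ times a fixed vector. So each eigenvalue below $1/4$ occurs in $\Sv$ at most once.

\subsubsection{Discrete series}
Let $\Psi\in L^2(\hh)$ be a lowest weight vector in a copy of $D_k^+$. Define a distribution $\theta$ on $\C\setminus\{0\}=\R^2\setminus\{0\}$ by
$$\ip{\widehat f}{\Psi}=\int f\bar\theta .$$
By equivariance, $\theta$ has weight $k$ and is annihilated by the lowering operator, which acts as a multiple of $\bar z\,\partial_z$. Hence $\theta=c\,\bar z^{-k}$.

Test this against $f(z)=\chi(|z|/\epsilon)\,e^{ik\arg z}$, where $\chi\in C_c^\infty(0,\infty)$ is nonnegative and not identically zero. The integral has modulus a fixed positive multiple of $|c|\,\epsilon^{2-k}$. On the other hand, the bound on $u(t)$ in Proposition~\ref{prop:wave}, applied to a radial majorant of $|f|$, gives $\|\widehat f\|_2=O(\epsilon)$. Since $k\ge2$, letting $\epsilon\to0$ shows that $c=0$. Thus $\Psi\perp\Sv$. The same argument applies to $D_k^-$, so $\Sv$ contains no discrete series.

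This gives the stated form of $\Sv$. Removing $\Sv$ from the decomposition in Theorem~\ref{theorem:plancherel} leaves the multiplicities of the principal and discrete series infinite, which gives the description of its orthogonal complement.\qed

\end{document}
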